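\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lem}{Lemma}[section]
\newtheorem{propn}[lem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\Gamma}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hq}{/\!\!/}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Poly-free towers for Artin groups]
{Poly-free towers for Artin groups without the labels 3 and 5}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Artin group is virtually poly-free whenever its defining
graph has no edge labeled 3 or 5, and more generally whenever such edges
lie in no triangle other than those with two labels 2. This answers a
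question of Bestvina for a class containing all even Artin groups, all
triangle-free Artin groups, and groups of arbitrarily large dimension in
which odd labels and commuting relations are mixed freely. The tower is
obtained by coloring the walls of the Coxeter group with finitely many
colors and killing the meridians of the pure Artin group one color at a
time.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \emph{poly-free tower of length $n$} for a group $G$ is a chain
\[ 1=G_0\trianglelefteq G_1\trianglelefteq\cdots\trianglelefteq G_n=G \]
whose successive quotients are free, of any rank. A group with such a tower
is \emph{poly-free}. It is \emph{normally poly-free} if the $G_i$ can be
taken normal in $G$, and \emph{virtually poly-free} if it has a poly-free
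subgroup of finite index.

Let $\g$ be a finite simplicial graph with vertex set $V$, each edge
$\{s,t\}$ carrying an integer label $m_{st}\ge2$. Put $m_{st}=\infty$ for
distinct vertices that are not joined. The \emph{Artin group} $A\g$ is
generated by $V$, with one relation $sts\cdots=tst\cdots$ for each edge,
both sides having $m_{st}$ letters. Setting $s^2=1$ for all $s$ gives the
\emph{Coxeter group} $W\g$, and the kernel $P\g$ of $A\g\to W\g$ is the
\emph{pure Artin group}.

Bestvina \cite[Question 2 and the discussion after it]{Be} asked whether
every Artin group is virtually poly-free. The answer is yes for the finite
types $A_n$, $B_n$, $D_n$ and $I_2(m)$ \cite{Br} and for some affine types
(see \cite{LR}). Right-angled Artin groups are poly-free \cite{DK,Ho,HS},
and Hermiller and \v{S}uni\'c \cite{HS} built a tower for them with one step
for each color in a proper coloring of $\g$. Poly-freeness was extended to
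even Artin groups of FC type by Blasco-Garc\'ia, Mart\'inez-P\'erez and
Paris \cite{BMP}, to large even Artin groups by Blasco-Garc\'ia \cite{BG},
and to further even groups by Wu \cite{Wu}, who raised the problem for all
even Artin groups. These arguments use the retraction that kills a
generator, which is not available at an edge with an odd label. With odd
labels present, Jankiewicz and Schreve \cite{JS} and Wu and Ye \cite{WY}
obtained virtual poly-freeness from splittings as graphs of free groups.
Their results cover the three-generator groups whose labels are not
$(2,3,\text{odd})$, together with some other groups, but such splittings
exist only in dimension at most two.

Here we treat a class with no bound on the dimension and no restriction on
the shape of $\g$. Call an edge of $\g$ \emph{essential} if its label is at
least $3$ and it lies in a triangle together with another edge of label at
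least $3$.

\begin{mainthm}\label{thm:A}
Suppose that no essential edge of $\g$ is labeled $3$ or $5$. Then $P\g$ is
normally poly-free and $A\g$ is virtually poly-free.
\end{mainthm}

Thus Bestvina's question has a positive answer if $\g$ has no label $3$ or
$5$, in particular if all labels are even, and also if $\g$ has no
triangles. For an example outside the earlier results, take the complete
graph on $v_1,\dots,v_n$, label the edges $\{v_i,v_{i+1}\}$ by $7$, and
label all other edges by $2$. This group is neither even nor of FC type,
and its dimension grows linearly with $n$. The word ``virtually'' cannot be
dropped: the triangle with labels $2,7,9$ satisfies the hypothesis, and its
Artin group is not poly-free \cite{WY}. By standard properties of poly-free
groups (see \cite[Section 2.1]{WY}), the groups in Theorem~\ref{thm:A} have
finite asymptotic dimension, and they have a subgroup of finite index that
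is locally indicable and satisfies the Baum--Connes conjecture with
coefficients.

Our proof keeps the idea of removing one color at a time from \cite{HS},
but applies it to the walls of $W\g$ in place of the vertices of $\g$. A
\emph{wall} is a reflection of $W\g$, and two distinct walls \emph{cross}
if they generate a finite group. For an edge $\{s,t\}$, each coset
$w\langle s,t\rangle$ spans a $2m_{st}$-gon in the Cayley graph of $W\g$,
which we call a \emph{polygon}. Its opposite edges are dual to the same
wall, so it has $m_{st}$ walls. Two of these are \emph{adjacent} in the
polygon if they are dual to consecutive edges. The polygon is
\emph{essential} if $\{s,t\}$ is. A \emph{separating coloring} is a map
from the set of walls to a finite, totally ordered set of colors such that
\begin{enumerate}
\item crossing walls have different colors, and
\item in each essential polygon, the two walls of highest color are not
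adjacent.
\end{enumerate}
In the right-angled case the second condition is empty, and any proper
coloring of $\g$ induces a separating coloring. Theorem~\ref{thm:A} rests
on the following two statements, one geometric and one combinatorial.

\begin{mainthm}\label{thm:B}
Suppose that no essential edge of $\g$ is labeled $3$. If $W\g$ has a
separating coloring with $n$ colors, then $P\g$ has a poly-free tower of
length $n$ consisting of normal subgroups.
\end{mainthm}

\begin{mainthm}\label{thm:C}
If no essential edge of $\g$ is labeled $3$ or $5$, then $W\g$ has a
separating coloring.
\end{mainthm}

We do not settle Bestvina's question in full. For the label $5$, all that
is missing is a separating coloring, and we find one in some cases at the
end of the paper. Essential edges labeled $3$, which occur in every
irreducible finite type of rank at least three, are beyond the geometric
part of the argument.

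Several ingredients have earlier models. Removing hyperplanes with free
kernel is the mechanism behind fiber-type arrangements \cite{FR}. Our
CAT(0) complexes are quotients of the Deligne complex of Charney and Davis
\cite{CD}. We check their curvature as Charney \cite{Ch} did for the
Deligne complex of a locally reducible group, using a different metric and
a girth estimate in the spirit of Appel and Schupp \cite{AS}. Finding
generators by letting a metric ball grow through an arrangement goes back
to \cite{ACT,AB}.

\subsection*{Organization}
Section~\ref{sec:background} collects the facts we use about poly-free,
Coxeter and Artin groups. In Section~\ref{sec:cat} we fill in some of the
walls of the Deligne complex and show that the result is CAT(0). In
Section~\ref{sec:free} we use distance functions on these complexes to
prove Theorem~\ref{thm:B}. Section~\ref{sec:depth} studies how a wall sits
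in its polygons, relative to a base point. Section~\ref{sec:color} uses
this to prove Theorems~\ref{thm:C} and~\ref{thm:A}, and ends with an
example.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}\label{sec:background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We abbreviate $A\g$, $W\g$, $P\g$ to $A$, $W$, $P$, and write $\bar g$ for
the image of $g\in A$ in $W$. For $T\subseteq V$, let $A_T$ and $W_T$ be
the subgroups generated by $T$, and let $P_T=A_T\cap P$. These are the
Artin, Coxeter and pure Artin groups of the subgraph spanned by $T$
\cite{vdL}. The set $T$ is \emph{spherical} if $W_T$ is finite.

\subsection{Poly-free groups}
Subgroups and extensions of poly-free groups are poly-free. Haglund and
Wise \cite{HW} proved that $W$ has a subgroup of finite index that embeds
in a finitely generated right-angled Artin group. The latter is poly-free
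\cite[Theorem A]{HS}, so we have the following.

\begin{propn}\label{propn:virtual}
If $P$ is poly-free, then $A$ is virtually poly-free.
\end{propn}

\subsection{Coxeter groups}
Our reference is \cite{Da}. The wall dual to the edge $\{w,ws\}$ of the
Cayley graph is $wsw^{-1}$. Walls are connected in the Davis complex. That
is, any two edges dual to the same wall are joined by a sequence of edges
in which consecutive ones are opposite in a polygon.

\begin{lem}\label{lem:proper}
There is a map $\kappa$ from the set of walls to a finite set that takes
different values on crossing walls.
\end{lem}

\begin{proof}
As $W$ is a finitely generated linear group, it has a torsion-free normal
subgroup $W_0$ of finite index. The product of two crossing walls is a
nontrivial torsion element, so their images in $W/W_0$ differ.
\end{proof}

\subsection{Pure Artin groups}
A \emph{meridian} of the wall $L$ is an element $gs^2g^{-1}$ with $g\in A$,
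$s\in V$ and $\bar gs\bar g^{-1}=L$. The meridians generate $P$. For a set
$\cS$ of walls, let $N(\cS)$ be the subgroup generated by the meridians of
the walls \emph{not} in $\cS$. It is normal in $P$, and
$gN(\cS)g^{-1}=N(\bar g\cS\bar g^{-1})$ for $g\in A$. Define
$N_T(\cS)\trianglelefteq P_T$ in the same way, using only $g\in A_T$ and
$s\in T$.

\begin{lem}\label{lem:retract}
For every $T\subseteq V$ we have $N(\cS)\cap P_T=N_T(\cS)$.
\end{lem}

\begin{proof}
The group $P$ is the fundamental group of the Salvetti complex, which has
vertex set $W$ and an oriented edge from $w$ to $ws$ for all $w\in W$ and
$s\in V$. Godelle and Paris \cite[Theorem 2.2]{GP} (see also \cite{CP})
constructed a retraction onto the Salvetti complex of $T$. It sends an edge
dual to a wall of $W_T$ to an edge dual to the same wall, preserving the
orientation, and it collapses all other edges. The induced retraction
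$P\to P_T$ therefore sends each meridian to $1$ or to a meridian of the same
wall in $P_T$. Hence it maps $N(\cS)$ into $N_T(\cS)$.
\end{proof}

For a wall $L$, define $h_L\colon A\to\Z$ by $h_L(1)=0$ and
\[ h_L(gs)=\begin{cases} h_L(g)+1, & \bar gs\bar g^{-1}=L,\\
 h_L(g), & \text{otherwise.}\end{cases} \]
This is well defined because the two sides of an Artin relation cross the
same walls, once each. For $x\in P$ we have $h_L(xg)=h_L(x)+h_L(g)$. The
value of $h_L$ is $2$ on the meridians of $L$ and $0$ on all other
meridians. So if $L\in\cS$, then $h_L$ is constant on the cosets $N(\cS)g$,
and the meridians of $L$ have infinite order modulo $N(\cS)$.

Let $T=\{s,t\}$ with $m=m_{st}<\infty$. Then $P_T$ is the fundamental group
of the complement of $m$ lines through the origin in $\mathbb C^2$, and it
has the standard presentation
\[ P_T=\langle x_1,\dots,x_m \mid x_m\cdots x_1 \text{ is central}\rangle,
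\qquad x_1=s^2,\ x_2=st^2s^{-1},\ \dots,\ x_m=t^2 . \]
There is one generator for each wall of $W_T$, and every meridian of that
wall in $P_T$ is conjugate to it in $P_T$. Killing some of the generators
gives the following.

\begin{lem}\label{lem:dihedral}
Let $T=\{s,t\}$ be an edge and let $K\in\cS$ be a wall of $W_T$. Then
$P_T/N_T(\cS)=F\times Z$, where $Z$ is infinite cyclic and $F$ is freely
generated by the $x_i$ that belong to the walls in $\cS-\{K\}$.
\end{lem}

\subsection{Complexes}
For piecewise Euclidean and piecewise spherical complexes we follow
\cite{BH}. All such complexes below have finitely many isometry types of
cells. We identify a poset with its order complex. If a group $M$ acts on a
complex $Y$, then $Y\hq M=EM\times_MY$ denotes the homotopy quotient. It
comes with a natural homomorphism $\pi_1(Y\hq M)\to M$, which is an
isomorphism when $Y$ is simply connected.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
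\section{Filled Deligne complexes are CAT(0)}\label{sec:cat}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next, no essential edge is labeled $3$. By the
classification of finite Coxeter groups, $T$ is then spherical if and only
if it spans a complete graph in which the edges of label at least $3$ are
pairwise disjoint. In particular, the irreducible components of a spherical
set have one or two elements.

Let $\g'$ be the graph $\g$ with every essential edge relabeled $4$ and
every other edge relabeled $2$. If two edges of label at least $3$ in a
complete subgraph of $\g$ share a vertex, then both are essential. It
follows that $\g$ and $\g'$ have the same spherical sets.

The \emph{Deligne complex} $D$ has as its vertices the cosets $gA_T$ with
$T$ spherical, and as its cubes the intervals $\tau=[gA_T,gA_{T'}]$ with
$T\subseteq T'$. It is simply connected \cite{CD}. We call $(T,T')$ the type
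of $\tau$. The group $A$ preserves types, distinct faces of a cube have
distinct types, and the stabilizer of $\tau$ is $gA_Tg^{-1}$.

The cubes $[A_T,A_{T'}]$ form a fundamental domain, which is the Davis
chamber of $W\g$ and also that of $W\g'$. We give it the Moussong metric
\emph{of $W\g'$}, and extend the metric to $D$ by translation. As in
\cite{CD,Ch}, the link of $\tau$ (the space of unit normal vectors) is a
spherical join
\begin{equation}\label{eq:join}
 \Lk(\tau)=\Lambda_{T_1}*\cdots*\Lambda_{T_k}*U .
\end{equation}
Here $T_1,\dots,T_k$ are the irreducible components of $T$ in $\g$, and the
factors are as follows.
\begin{itemize}
\item $U$ is the link of the simplex $T'$ in the nerve of $W\g'$. It is
CAT(1) by Moussong's theorem \cite{Mo}, \cite[Chapter 12]{Da}.
\item $\Lambda_{\{s\}}$ is the discrete set $\langle s\rangle$.
\item $\Lambda_{\{s,t\}}$ is the graph whose edges are the elements of
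$A_{\{s,t\}}$ and whose vertices are the cosets of $\langle s\rangle$ and
$\langle t\rangle$. Its edges have length $\pi/4$ if $\{s,t\}$ is essential
and $\pi/2$ otherwise.
\end{itemize}

For a set $\cS$ of walls, define the \emph{filled Deligne complex}
\[ X(\cS)=N(\cS)\backslash D . \]
It is a piecewise Euclidean complex. It is simply connected by Armstrong's
theorem \cite{Arm}, since $N(\cS)$ is generated by elements with fixed
points. To describe the link of the image of $\tau$, translate $\tau$ and
$\cS$ so that $g=1$. By Lemma~\ref{lem:retract}, the stabilizer of $\tau$ in
$N(\cS)$ is $N_T(\cS)=N_{T_1}(\cS)\times\cdots\times N_{T_k}(\cS)$. So the
link is obtained from \eqref{eq:join} by replacing each $\Lambda_{T_i}$ with
\[ \Lambda_{T_i}(\cS)=N_{T_i}(\cS)\backslash\Lambda_{T_i}. \]

Let $T=\{s,t\}$ with $3\le m=m_{st}<\infty$. The group $H=P_T/N_T(\cS)$ acts
on the graph $\Lambda_T(\cS)$, freely on edges, and the quotient is a cycle
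$C$ of length $2m$. The vertices of $C$, in cyclic order, lie on the walls
$L_1,\dots,L_m,L_1,\dots,L_m$ of $W_T$, and consecutive walls in this list
are adjacent. The stabilizer in $H$ of a vertex over the wall $L$ is
generated by a meridian of $L$. It acts simply transitively on the edges at
that vertex lying over a given edge of $C$. In particular, the vertex has
valence two if $L\notin\cS$.

Call $\cS$ \emph{admissible} if every essential polygon with at least two
walls in $\cS$ has two non-adjacent walls in $\cS$. This property is
invariant under conjugation by $W$.

\begin{lem}\label{lem:girth}
Let $\cS$ be admissible and let $T=\{s,t\}$ be as above. Every embedded
cycle in $\Lambda_T(\cS)$ has at least $4$ edges, and at least $8$ edges if
$T$ is essential.
\end{lem}

\begin{proof}
Suppose that $\gamma$ is a shorter cycle. It has fewer than $2m$ edges, so
its image in $C$ lifts to a closed walk in the universal cover of $C$. This
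walk covers an arc $I$ with at most three edges, and with only one edge if
$T$ is not essential. In both cases $I$ has fewer than $m$ edges, so its
vertices lie on distinct walls.

Let $L$ be the wall at an end of $I$. At a vertex over this end, $\gamma$
arrives and leaves over the same edge of $C$, so $L\in\cS$. Thus $h_L$ is
defined on the edges of $\Lambda_T(\cS)$. It takes distinct values on the
edges at a vertex over $L$, and it is constant on the edges at any other
vertex. Since $\gamma$ is closed, it passes over this end of $I$ at least
twice. Hence it passes at least four times over each end edge of $I$.

This is a contradiction unless $T$ is essential and $I$ is a single edge.
In that case the two walls of $I$ are adjacent and lie in $\cS$, so
admissibility provides a third wall of $W_T$ in $\cS$. After translating,
$\gamma$ contains the edge $1$. By Lemma~\ref{lem:dihedral}, $s^2$ and $t^2$
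freely generate a subgroup of $H$. The component of the preimage of $I$
containing the edge $1$ is the graph of cosets of $\langle s^2\rangle$ and
$\langle t^2\rangle$ in this subgroup. That graph is a tree, so it cannot
contain $\gamma$.
\end{proof}

\begin{propn}\label{propn:cat}
If $\cS$ is admissible, then $X(\cS)$ is CAT(0).
\end{propn}

\begin{proof}
By Lemma~\ref{lem:girth}, the graphs $\Lambda_{T_i}(\cS)$ have girth at
least $2\pi$. So every link is a join of CAT(1) complexes, and is therefore
CAT(1). As $X(\cS)$ is simply connected, the link criterion
\cite[Chapter II.5]{BH} applies.
\end{proof}

A straight segment in a closed cell is a local geodesic. Hence the closed
cubes of $X(\cS)$ are convex, and so are the closed simplices of its links.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Removing one color has free kernel}\label{sec:free}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

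Fix admissible sets $\cS'\subseteq\cS$ such that no two walls of
$\cS-\cS'$ cross. We will show in Proposition~\ref{propn:free} that
$M=N(\cS')/N(\cS)$ is free. Two lemmas about links come first.

\begin{lem}\label{lem:ball}
Let $R$ be a CAT(1) piecewise spherical simplicial complex and let
$\eta\in R$. The poset $Q$ of closed simplices at distance less than
$\pi/2$ from $\eta$ is contractible.
\end{lem}

\begin{proof}
The open ball $B$ of radius $\pi/2$ about $\eta$ is convex and contractible.
Map $B$ to $Q$ by sending each point to the smallest simplex containing it.
The preimage of $\{\sigma'\mid\sigma'\supseteq\sigma\}$ is the intersection
of $B$ with the open star of $\sigma$. It contracts along geodesics to any
point of $B$ in the interior of $\sigma$. By McCord's theorem
\cite[Theorem 6]{Mc}, $B$ and $Q$ have the same weak homotopy type.
\end{proof}

\begin{lem}\label{lem:local}
Let $T$ be an irreducible spherical set such that $W_T$ has a wall $L$ in
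$\cS-\cS'$, and let $M_T=N_T(\cS')/N_T(\cS)$. For $\xi\in\Lambda_T(\cS')$,
let $Q$ be the poset of closed simplices of $\Lambda_T(\cS')$ at distance
less than $\pi/2$ from $\xi$, and let $\wt Q$ be its preimage in
$\Lambda_T(\cS)$. Then $M_T$ is free, $\wt Q\hq M_T$ is connected, and
$\pi_1(\wt Q\hq M_T)$ maps isomorphically onto a free factor of $M_T$.
\end{lem}

\begin{proof}
If $|T|=1$, then $M_T\cong\Z$ and $\wt Q$ is a single free orbit, so
$\wt Q\hq M_T$ is contractible.

Let $|T|=2$. Any two walls of $W_T$ cross, so $L$ is the only one in
$\cS-\cS'$. Thus $M_T$ is the normal closure in $H=P_T/N_T(\cS)$ of a
meridian $x_L$ of $L$. If no wall of $W_T$ lies in $\cS'$, then
$M_T=\langle x_L\rangle\cong\Z$. Otherwise, apply Lemma~\ref{lem:dihedral}
with $K\in\cS'$ to write $H=(\langle x_L\rangle*F_0)\times Z$. Then $M_T$ is
free with basis
\begin{equation}\label{eq:basis}
 \{\,f x_Lf^{-1}\mid f\in F_0\,\}.
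\end{equation}
In both cases, every meridian of $L$ generates a free factor of $M_T$.

Choose a closed edge $e$ containing $\xi$. If $T$ is not essential, the
vertices in $Q$ are endpoints of $e$. If $T$ is essential, they are
endpoints of $e$ or neighbors of these. By Lemma~\ref{lem:girth}, applied to
$\cS'$, they span a tree. The order complex of $Q$ is this tree with some
half-edges attached. In $M_T$, the stabilizer of a vertex over $L$ is
infinite cyclic, and all other vertex and edge stabilizers are trivial. So
$\wt Q\hq M_T$ is connected, and its fundamental group is the free product
of the stabilizers of the vertices over $L$ in a lift of $Q$. If $Q$ has at
most one vertex over $L$, we are done.

Suppose that it has more. Then $T$ is essential. The vertices in $Q$ lie
over four consecutive vertices of the cycle $C$, and these lie on distinct
walls because $m_{st}\ge4$. Consequently the vertices of $Q$ over $L$ are
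all joined to one endpoint $a$ of $e$, by edges lying over a single edge of
$C$. The wall $L'$ under $a$ is adjacent to $L$. It belongs to $\cS'$, since
otherwise $a$ would have valence two. After translating, we may take the
edge $1$ to be one of the lifted edges, so that $\{x_L,x_{L'}\}=\{s^2,t^2\}$.
The stabilizers in question are then generated by the elements
$x_{L'}^{\,j}x_Lx_{L'}^{-j}$, with $j$ in some set of integers.

Since $\cS$ is admissible and $L,L'$ are adjacent, $W_T$ has a third wall
$K$ in $\cS$, and $K\in\cS'$. With this choice of $K$, the element $x_{L'}$
is a basis element of $F_0$. So the elements $x_{L'}^{\,j}x_Lx_{L'}^{-j}$
are distinct members of the basis \eqref{eq:basis}.
\end{proof}

\begin{propn}\label{propn:free}
The group $M=N(\cS')/N(\cS)$ is free.
\end{propn}

\begin{proof}
The group $M$ acts on the simply connected complex $X(\cS)$, with quotient
the CAT(0) complex $X'=X(\cS')$. Let $\cP$ be the poset of closed cubes of
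$X'$. For an upward closed subset $Q\subseteq\cP$, let $\wt Q$ be its
preimage in the poset of cubes of $X(\cS)$, and put $Y(Q)=\wt Q\hq M$. Thus
$\pi_1Y(\cP)=M$.

\emph{Stars.} For $\tau\in\cP$, let $\St(\tau)$ be the set of cubes
containing $\tau$, and let $M_\tau$ be the stabilizer of a lift of $\tau$.
No cube contains two lifts of $\tau$, so $Y(\St(\tau))$ is a classifying
space for $M_\tau$. After translating, $\tau$ is the image of
$[A_T,A_{T'}]$. At most one wall of the finite group $W_T$ lies in
$\cS-\cS'$. If there is none, then $M_\tau=1$. If there is one, it belongs
to one component $T_i$, and $M_\tau=M_{T_i}$. So $M_\tau$ is always free.
Write
\[ \Lk(\tau)=\Lambda'*R, \]
where $\Lambda'=\Lambda_{T_i}(\cS')$ in the second case and $\Lambda'$ is
empty in the first. The complex $R$ is CAT(1). The link of the lift of
$\tau$ is $\Lambda*R$, where $\Lambda$ is $\Lambda_{T_i}(\cS)$ or empty,
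respectively, and $M_\tau$ acts trivially on $R$.

\emph{The filtration.} Fix a point $o\in X'$. For each $r$, only finitely
many of the numbers $d(o,\sigma)$ with $\sigma\in\cP$ are at most $r$.
Indeed, a geodesic of length at most $r$ lies in a union of boundedly many
cubes \cite[I.7.28]{BH}, and there are finitely many such unions up to
cellular isometry. List these numbers as $0=r_0<r_1<\cdots$, and let
\[ \cP_k=\{\sigma\in\cP\mid d(o,\sigma)\le r_k\}. \]
These sets are upward closed and exhaust $\cP$. The set $\cP_0$ is the star
of the smallest cube containing $o$, so $\pi_1Y(\cP_0)$ is free. We will
show that $Y(\cP_k)$ is connected and that $\pi_1Y(\cP_k)$ is the free
product of $\pi_1Y(\cP_{k-1})$ with a free group. Then $M$ is an increasing
union of free groups, each a free factor of the next, and so it is free.

Each cube in $\cP_k-\cP_{k-1}$ is convex, so it has a unique point $p$
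nearest to $o$. Let $\tau_p$ be the smallest cube containing $p$. If one
cube of $\cP_k-\cP_{k-1}$ is a face of another, the two have the same
nearest point. It follows that the order complex of $\cP_k$ is obtained from
that of $\cP_{k-1}$ by attaching each $\St(\tau_p)$ along
\[ E_p=\St(\tau_p)\cap\cP_{k-1}, \]
and that different stars meet only inside $\cP_{k-1}$. By van Kampen's
theorem, it suffices to show that \emph{$Y(E_p)$ is connected and
$\pi_1Y(E_p)$ maps isomorphically onto a free factor of $M_{\tau_p}$.}

\emph{The attaching sets.} Put $\tau=\tau_p$, and let $\xi$ be the direction
at $p$ of the geodesic to $o$. Since $p$ is interior to $\tau$ and is its
point nearest to $o$, the direction $\xi$ is normal to $\tau$. So
$\xi\in\Lambda'*R$. The cubes in $\St(\tau)$ correspond to the joins
$\sigma_1*\sigma_2$ of possibly empty simplices of $\Lambda'$ and $R$. Such a
cube lies in $E_p$ if and only if $p$ is not its nearest point to $o$. This
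happens exactly when $d(\xi,\sigma_1*\sigma_2)<\pi/2$.

Let $\xi_1\in\Lambda'$ and $\xi_2\in R$ be the components of $\xi$; one of
them may be absent. Let $Q_i$ be the poset of simplices of the corresponding
factor at distance less than $\pi/2$ from $\xi_i$, and let $Q_i$ be empty if
$\xi_i$ is absent. By the distance formula in a spherical join,
$d(\xi,\sigma_1*\sigma_2)<\pi/2$ if and only if $\sigma_1\in Q_1$ or
$\sigma_2\in Q_2$. Hence $Y(E_p)=\wt E\hq M_\tau$, where
\[ \wt E=(\wt Q_1\times\widehat R)\cup(\widehat\Lambda\times Q_2). \]
Here $\wt Q_1$ is the preimage of $Q_1$ in $\Lambda$, and $\widehat R$ and
$\widehat\Lambda$ are the posets of simplices with the empty simplex
included. Both are cones. The two parts of $\wt E$ are upward closed and
intersect in $\wt Q_1\times Q_2$.

If $\xi_2$ is present, then $Q_2$ is contractible by Lemma~\ref{lem:ball}.
The inclusion of $\wt Q_1\times Q_2$ in the first part is then a homotopy
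equivalence, and the second part is contractible. So $\wt E$ is
contractible, and $\pi_1Y(E_p)$ maps isomorphically onto $M_\tau$. If
$\xi_2$ is absent, then $\wt E=\wt Q_1\times\widehat R$ is equivariantly
homotopy equivalent to $\wt Q_1$, and Lemma~\ref{lem:local} applies.
\end{proof}

\begin{thmB}
Suppose that no essential edge of $\g$ is labeled $3$. If $W\g$ has a
separating coloring with $n$ colors, then $P\g$ has a poly-free tower of
length $n$ consisting of normal subgroups.
\end{thmB}

\begin{proof}
Number the colors $1<\cdots<n$, and let $\cS_j$ be the set of walls of color
greater than $j$. If an essential polygon has at least two walls in $\cS_j$,
then its two walls of highest color are in $\cS_j$, and they are not
adjacent. So $\cS_j$ is admissible. The walls in $\cS_{j-1}-\cS_j$ have the
same color, so no two of them cross. By Proposition~\ref{propn:free},
\[ 1=N(\cS_0)\le N(\cS_1)\le\cdots\le N(\cS_n)=P \]
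is the required tower.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The depth of a wall in its polygons}\label{sec:depth}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section concerns only the Coxeter group. We assume that
\begin{itemize}
\item[$(*)$] every label is $2$ or odd, and in a triangle with at least two
odd labels every odd label is at least $7$.
\end{itemize}
The even labels will be restored in Section~\ref{sec:color}.

Write $s\perp t$ if $m_{st}=2$, and put $s^\perp=\{t\mid t\perp s\}$. A pair
$\{s,t\}$, or a polygon $wW_{\{s,t\}}$, is \emph{odd} if $m_{st}$ is finite
and odd. A generator $s$ is a \emph{descent} of $w$ if $ws$ is shorter than
$w$. The shortest element of a polygon is its \emph{gate}. We write
$p_{st}(w)$ for the distance from $w$ to the gate of $wW_{\{s,t\}}$. The
following standard facts are used throughout.
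\begin{itemize}
\item If $s\ne t$ are descents of $w$, then $m_{st}<\infty$ and
$p_{st}(w)=m_{st}$. In particular, $s$ is a descent of $wt$.
\item If $t$ is a descent of $w$ and $p_{st}(w)\ge2$, then $s$ is a descent
of $wt$.
\item If $v\perp s$, then $s$ is a descent of $w$ if and only if it is a
descent of $wv$. If also $v\perp t$, then $p_{st}(wv)=p_{st}(w)$.
\end{itemize}

For an odd pair $\{s,t\}$, say that $w$ is \emph{$\{s,t\}$-deep} if
$p_{st}(w)\ge3$, or if $m_{st}\le5$ and $p_{st}(w)\ge2$.

\begin{lem}\label{lem:deep}
If $w$ is $\{s,t\}$-deep, then every descent of $w$ outside $\{s,t\}$
commutes with both $s$ and $t$.
\end{lem}

\begin{proof}
Take a counterexample with $w$ as short as possible, and let $u$ be the
offending descent. We may assume that $t$ is a descent of $w$. Then $s$ and
$u$ are descents of $wt$, so $s,t,u$ span a triangle with at least two odd
labels. By $(*)$ these are at least $7$, and so $p_{st}(w)\ge3$.

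If $m_{tu}$ is odd, then $p_{tu}(wt)=m_{tu}-1$. So $wt$ is $\{t,u\}$-deep,
and it has the descent $s$, which does not commute with $t$. If $t\perp u$,
then $m_{su}$ is odd and $p_{su}(wts)=m_{su}-1$. So $wts$ is $\{s,u\}$-deep,
and it has the descent $t$, which does not commute with $s$. Each case gives
a shorter counterexample.
\end{proof}

An \emph{edge of the wall $L$} is a pair $(w,s)$ such that $wsw^{-1}=L$ and
$s$ is not a descent of $w$. Its \emph{class} consists of the pairs $(wy,s)$
with $y\in W_{s^\perp}$, all of which are edges of $L$.

\begin{lem}\label{lem:class}
Let $(w,s)$ be an edge of a wall, with $p_{st}(w)\ge2$ for an odd pair
$\{s,t\}$. Let $w_0$ be the shortest element of $wW_{s^\perp}$.
\begin{enumerate}
\item We have $w\in w_0W_{s^\perp\cap t^\perp}$ and $p_{st}(w_0)=p_{st}(w)$.
\item If $w_0$ has a descent $u\ne t$, then $w$ is not $\{s,t\}$-deep,
$u\perp t$, the label $m_{su}$ is odd and at least $7$,
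$p_{su}(w_0t)=m_{su}$, and $p_{su}(w_0)=1$.
\item If $y\in W_{s^\perp}$ and $u\notin s^\perp$ is a descent of $w_0y$,
then $u$ is a descent of $w_0$ and $y\in W_{s^\perp\cap u^\perp}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Note that $t$ is a descent of $w$ and $s$ is a descent of $wt$. Let
$v\in s^\perp$ be a descent of $w$. If $m_{tv}$ were odd, then $wt$ would be
$\{t,v\}$-deep with the descent $s$, contrary to Lemma~\ref{lem:deep}. So
$v\perp t$. Replace $w$ by $wv$ and repeat.

(2) We have $u\notin s^\perp$ by the choice of $w_0$, so $w_0$ is not
$\{s,t\}$-deep by Lemma~\ref{lem:deep}, and neither is $w$. Both $s$ and $u$
are descents of $w_0t$. So $m_{su}$ is odd, $p_{su}(w_0t)=m_{su}$, and
$m_{su},m_{st}\ge7$ by $(*)$. If $m_{tu}$ were odd, then $w_0t$ would be
$\{t,u\}$-deep with the descent $s$. So $u\perp t$.

Suppose that $p_{su}(w_0)\ge2$. Then $s$ and $t$ are descents of $w_0u$, so
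$p_{st}(w_0uts)=m_{st}-2$, and $w_0uts$ is $\{s,t\}$-deep. But
$w_0uts=w_0tus$ has the descent $u$, contrary to Lemma~\ref{lem:deep}.

(3) We use induction on the length of $y$. Write $y=y'v$ with $y'$ shorter
and $v\in s^\perp$. Then $u$ and $v$ are descents of $w_0y$, so $u$ is a
descent of $w_0y'$. By induction, $u$ is a descent of $w_0$ and
$y'\in W_{s^\perp\cap u^\perp}$. In particular $m_{su}$ is odd, by (2) or
because $u=t$. It remains to show that $v\perp u$.

Otherwise $m_{uv}$ is odd and at least $7$, and $p_{uv}(w_0y')=m_{uv}-1$.
By Lemma~\ref{lem:deep}, the last letter of $y'$ commutes with $u$ and $v$,
and deleting it does not change $p_{uv}$. Repeating this, we get
$p_{uv}(w_0)=m_{uv}-1$. The descent $t$ of $w_0$ is different from $v$, so by
Lemma~\ref{lem:deep} it either equals $u$ or commutes with $u$ and $v$. In
both cases $w_0t$ is $\{u,v\}$-deep. But $w_0t$ has the descent $s$, which
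does not commute with $u$. This is a contradiction.
\end{proof}

Let $X$ be an odd polygon with label $m$. List its walls as
$L_0,\dots,L_{m-1}$, in the order in which they are crossed by one of the
two paths of length $m$ from the gate to the opposite vertex. Then $L_k$ is
adjacent to $L_{k\pm1}$, with indices modulo $m$. The polygon contains two
edges $(w,s)$ of $L_k$, which we call its \emph{ends} in $X$. The
\emph{position} of an end is the distance from $w$ to the gate. The two
positions are $k$ and $m-1-k$, and the smaller one is the \emph{depth} of
$L_k$ in $X$. The two walls of depth $0$ are the \emph{basic} walls of $X$.

The polygons $wW_{\{s,t\}}$ and $wyW_{\{s,t\}}$, with
$y\in W_{s^\perp\cap t^\perp}$, are called \emph{equivalent}. Equivalent
polygons have the same walls, and corresponding ends have the same class and
the same position.

\begin{lem}\label{lem:wall}
Suppose that $L$ has depth $d\ge2$ in an odd polygon $X$ with label at least
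$7$. Let $Z$ be an odd polygon that has $L$ as a wall and is not equivalent
to $X$.
\begin{enumerate}
\item If $d\ge3$, then $L$ is basic in $Z$. Moreover, every class of edges
of $L$ contains a pair $(w,s)$ such that $w$ is $\{s,t\}$-deep for some $t$.
\item If $d=2$ and $L$ is not basic in $Z$, then $L$ has an end of position
$1$ in $Z$, and this end is in the same class as the end of position $2$ in
$X$.
\end{enumerate}
\end{lem}

\begin{proof}
Form a graph $\mathcal G$ whose vertices are the classes of edges of $L$. It
has one arc for each equivalence class of odd polygons having $L$ as a wall,
and this arc joins the classes of the two ends. Since walls are connected,
so is $\mathcal G$. Call an end $(w,s)$ in the polygon $wW_{\{s,t\}}$ deep
if $w$ is $\{s,t\}$-deep.

Lemma~\ref{lem:class} says the following about a vertex of $\mathcal G$. If
one arc has a deep end there, then all other ends there have position $0$.
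If one arc has an end of position $2$ there, then every other end there has
position $0$, or has position $1$ in a polygon with label at least $7$.

Follow a path in $\mathcal G$ that starts with the arc $X$ and does not
backtrack. The path enters its first vertex through an end of position at
least $d$. Whenever it leaves a vertex through an end of position $0$, or
of position $1$ in a polygon with label at least $7$, it enters the next
vertex through an end of position $m-1$ or $m-2$, respectively, and that end
is deep. By induction, every vertex after the first is entered through a
deep end and left through an end of position $0$. The same is true of the
first vertex, unless it is entered through an end of position $2$. Every
vertex and every arc of $\mathcal G$ is reached by such a path, and both
assertions follow.
\end{proof}

Call a wall \emph{special} if it has depth $3$ in some odd polygon. Such a
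polygon has label at least $7$. By Lemma~\ref{lem:wall} it is unique up to
equivalence, and we call it the \emph{home} of the wall. A special wall is
basic in all its other odd polygons. Call a wall \emph{low} if it has depth
$2$ in some polygon with label $7$. No wall is both special and low.

\begin{lem}\label{lem:twospecial}
Suppose that both basic walls of an odd polygon are special. Then the home
of one of them has a basic wall that is not special.
\end{lem}

\begin{proof}
Replace the polygon by an equivalent one, $wW_{\{s,u\}}$, whose gate $w$ is
as short as possible. Then no descent of $w$ commutes with both $s$ and $u$.
The basic walls have the edges $(w,s)$ and $(w,u)$, and
Lemmas~\ref{lem:wall}(1) and~\ref{lem:class} apply to both classes. They
show that $w\ne1$. They also show that if $(w',s)$ is in the class of
$(w,s)$ and $v\notin s^\perp$ is a descent of $w'$, then $w'$ is
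$\{s,v\}$-deep. The same holds with $u$ in place of $s$.

Let $t$ be a descent of $w$. By symmetry we may assume that
$t\notin s^\perp$, so $w$ is $\{s,t\}$-deep. The generators $s,t,u$ will be
seen to span a triangle in each of the two cases below, so that $(*)$
applies to them.

Suppose first that $t\notin u^\perp$. Then $w$ is also $\{t,u\}$-deep, so
$s$ and $u$ are descents of $wt$. Hence $wts$ is $\{s,u\}$-deep and has the
descent $t$, contrary to Lemma~\ref{lem:deep}.

Therefore $t\perp u$, and $m_{st},m_{su}\ge7$. The edge $(wt,u)$ is in the
class of $(w,u)$, and $s$ is a descent of $wt$. So $p_{su}(wt)\ge3$. Put
$z=wtsu$. Then $s$ is a descent of $z$. So is $t$, because $t$ is a descent
of $wts$ and commutes with $u$. Thus $p_{st}(z)=m_{st}$, and both $zs$ and
$zsts$ are $\{s,t\}$-deep. By Lemma~\ref{lem:deep}, $u$ is a descent of
neither.

It follows that $zs$ is the gate of the polygon $X=wtW_{\{s,u\}}$, and that
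the end $(wt,u)$ has position $3$. So $X$ is the home of the wall of
$(w,u)$. One basic wall of $X$ has the edge $(zs,u)$, and hence also the
edge $(zst,u)$. Since $s$ is a descent of $zst$ and $u$ is not a descent of
$zsts$, we have $p_{su}(zst)=1$. This basic wall has depth $1$ in an odd
polygon, so it is not special.
\end{proof}

\begin{lem}\label{lem:twolow}
In a polygon with label $7$, at least one of the two walls of depth $1$ is
not low.
\end{lem}

\begin{proof}
Replace the polygon by an equivalent one, $zW_{\{s,u\}}$, whose gate $z$ is
as short as possible. The ends of position $1$ are $(zu,s)$ and $(zs,u)$.

Suppose that the wall of $(zu,s)$ is low. By Lemma~\ref{lem:wall}(2), the
class of $(zu,s)$ contains an edge $(w,s)$ with $p_{st}(w)=2$, for an odd
pair $\{s,t\}$ with $t\ne u$. By Lemma~\ref{lem:class}(3), $zu=w_0y$ with
$y\in W_{s^\perp\cap u^\perp}$, and the choice of $z$ forces $y=1$. By
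Lemma~\ref{lem:class}(2), $t\perp u$ and $p_{su}(zut)=7$. So $t$ is a descent
of $z$, and $zt$ is $\{s,u\}$-deep.

If the wall of $(zs,u)$ is also low, the same argument gives a descent $t'$
of $z$ with $t'\perp s$ and $m_{ut'}$ odd. Then $t'\ne t$, so $t'$ is a
descent of $zt$. This contradicts Lemma~\ref{lem:deep}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Separating colorings exist}\label{sec:color}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Still assuming $(*)$, define the \emph{level} of a wall $L$ by
\[ \lambda(L)=\begin{cases}
 3, & L \text{ is special, and both basic walls of its home are special},\\
 2, & L \text{ is any other special wall},\\
 0, & L \text{ is low},\\
 1, & \text{otherwise.}
\end{cases} \]

\begin{propn}\label{propn:level}
Assume $(*)$, and let $X$ be an odd polygon with label $m\ge7$. Order its
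walls by level, breaking ties in any way. Then the two highest walls are not
adjacent.
\end{propn}

\begin{proof}
The special walls of $X$ are its walls of depth $3$, and possibly some of
its basic walls. There is one wall of depth $3$ if $m=7$, and there are two
non-adjacent ones if $m\ge9$. No wall of depth $3$ is adjacent to a basic
wall.

Suppose that both basic walls are special. Then the walls of depth $3$ have
level $3$. By Lemma~\ref{lem:twospecial}, at most one basic wall has level
$3$. So the highest wall has depth $3$, or the second highest does. Both are
special, and hence they are not adjacent.

Suppose now that at most one basic wall is special. Then the special walls
of $X$ are pairwise non-adjacent, and we are done if there are at least two.
Otherwise $m=7$, and the highest wall is the wall of depth $3$. The two
walls adjacent to it are low. By Lemma~\ref{lem:twolow}, some wall of $X$
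has level $1$. So the second highest wall has level $1$, and it is not
adjacent to the highest.
\end{proof}

We now drop the assumption $(*)$.

\begin{thmC}
If no essential edge of $\g$ is labeled $3$ or $5$, then $W\g$ has a
separating coloring.
\end{thmC}

\begin{proof}
Let $\g^\circ$ be obtained from $\g$ by replacing every even label by $2$.
Two odd edges in a common triangle are essential in $\g$, so $\g^\circ$
satisfies $(*)$. The identity on $V$ induces a homomorphism
$\psi\colon W\g\to W\g^\circ$, which takes walls to walls. Let $\lambda$ be
the level function of $W\g^\circ$. Let $\kappa$ and $\kappa^\circ$ be given
by Lemma~\ref{lem:proper} for $W\g$ and $W\g^\circ$, and order their values
arbitrarily. Color a wall $L$ of $W\g$ by the triple
\[ c(L)=\bigl(\lambda(\psi(L)),\ \kappa^\circ(\psi(L)),\ \kappa(L)\bigr), \]
and order the triples lexicographically. Crossing walls differ in the last
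entry. Let $X$ be an essential polygon, with label $m$.

If $m$ is odd, then $m\ge7$, and $\psi$ maps $X$ isomorphically onto a
polygon of $W\g^\circ$. The first two entries of $c$ already order the walls
of $X$, and Proposition~\ref{propn:level} shows that the two highest are not
adjacent.

If $m$ is even, then $m\ge4$. Taken in cyclic order, the walls of $X$ are
mapped alternately to two crossing walls of $W\g^\circ$. So the pair formed
by the first two entries of $c$ alternates between two different values. The
higher value is taken on $m/2\ge2$ pairwise non-adjacent walls, and the two
highest walls are among these.
\end{proof}

\begin{thmA}
Suppose that no essential edge of $\g$ is labeled $3$ or $5$. Then $P\g$ is
normally poly-free and $A\g$ is virtually poly-free.
\end{thmA}

\begin{proof}
Theorems~\ref{thm:C} and~\ref{thm:B} show that $P\g$ is normally poly-free.
Now apply Proposition~\ref{propn:virtual}.
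\end{proof}

The colors in the proof of Theorem~\ref{thm:C} depend on the base point of
the Cayley graph. For this reason we do not claim that the tower is
normalized by a subgroup of finite index in $A\g$.

We finish with an example in which Theorem~\ref{thm:B} applies although
Theorem~\ref{thm:C} does not. Let $\g$ be any graph all of whose labels are
$5$. Let $\Delta=\langle a,b\rangle$ be the dihedral Coxeter group of order
$10$, and order its five walls so that the two highest are not adjacent. For
$v\in V$, let $f_v\colon W\g\to\Delta$ send $v$ to $a$ and every other
generator to $b$. On a polygon $wW_{\{s,t\}}$, the map $f_v$ is an
isomorphism of polygons if $v\in\{s,t\}$, and it is constant on walls
otherwise. Enumerate $V$ as $v_1,\dots,v_n$, and color a wall $L$ by
\[ \bigl(f_{v_1}(L),\dots,f_{v_n}(L),\kappa(L)\bigr), \]
with the lexicographic order. The walls of a polygon are ordered by the
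first entry that is not constant on them, so the two highest are not
adjacent. This coloring is separating. Hence $P\g$ is normally poly-free and
$A\g$ is virtually poly-free in this case as well.

\end{document}
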